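\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Vv}{\mathbb V}
\newcommand{\Ww}{\mathbb W}
\newcommand{\Oo}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ivol}{Ivol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}
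\DeclareMathOperator{\di}{div}

\begin{document}

\title[Hodge ranks and Iitaka volumes]{Hodge ranks and Iitaka volumes with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety of any non-negative Kodaira dimension, we bound the rank of the transcendental middle cohomology by the Iitaka volume times a constant depending only on the dimension. The result extends to klt pairs and their covers. As an application, the Iitaka volume linearly bounds the monodromy divisor of the variation of Hodge structure in the canonical bundle formula. No bound on a polarization of the fibers is assumed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec: introduction}

The ground field is $\Cc$.

Let $(X,\De)$ be a projective klt pair with $K_X+\De$ semi-ample, and let $f:X\to Z$ be its Iitaka fibration. The canonical bundle formula reads
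\[
K_X+\De\sim_\Qq f^*(K_Z+D_{\rm div}+D_{\rm mod}),
\]
and the volume of the divisor in parentheses is the Iitaka volume $\Ivol(K_X+\De)$. The moduli part $D_{\rm mod}$ is the Hodge line bundle of a variation of Hodge structure on an open subset of $Z$. Prokhorov and Shokurov \cite{PS09} conjectured that a bounded multiple of it is base-point free as a b-divisor. Li \cite{Li20} introduced a variant of this conjecture. Assuming it and good minimal models, he showed that Iitaka volumes satisfy the DCC and that fixing the Iitaka volume bounds $Z$. Behind these applications is a general question: how much of the fibration does the Iitaka volume control?

A good deal is now known. The moduli part is b-semi-ample \cite{BFMT25}. The effective version holds in relative dimension at most two (see \cite{EFGMS25, FX26}). The effective Iitaka fibration conjecture and the index conjecture are proved in \cite{OAI26a, OAI26b, HLS26}, and the DCC for Iitaka volumes with rational coefficients in \cite{HLS26}. For a canonical variety with trivial canonical divisor, the rank of the Hodge structure generated by the top form is bounded in terms of the dimension \cite{OAI26b, HLS26}; see also \cite{Xu26}. These results concern the base, the line bundle $D_{\rm mod}$, or a single fiber. Bounds for the total space are available when the fibers carry a polarization of bounded volume (see \cite{Zhu26} and the references there), and for certain abelian and symplectic fibrations \cite{EFGMS25}. For general Calabi--Yau fibers no bounded polarization is known.

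In this paper we bound the Hodge theory of the total space and of the fibration, in every dimension and for arbitrary klt Calabi--Yau fibers. Let $r(X)$ be the rank of the transcendental part of the middle cohomology of $X$ (see Section \ref{subsec: notation}). It is a birational invariant. There are three results.

(1) Every smooth projective variety $X$ of dimension $n$ with $\kappa(X)\geq0$ satisfies
\[
r(X)\leq C_n\cdot\Ivol(K_X).
\]
The same holds for klt pairs with coefficients in a rational DCC set, and for their covers of bounded degree (see Theorem \ref{thm: main}). For $\kappa(X)=0$ this contains the rank bound quoted above. For $\kappa(X)>0$ linear growth is the best possible.

(2) The variation of Hodge structure defining $D_{\rm mod}$ has non-scalar local monodromy along a divisor whose degree, on a suitable model of $Z$, is at most $C\cdot\Ivol(K_X+\De)$ (see Corollary \ref{cor: higher base}). For a klt-trivial fibration over a curve, the number of such points is at most
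\[
C\cdot\big(\deg(K_Z+D_{\rm div}+D_{\rm mod})+3\big)
\]
(see Theorem \ref{thm: curve}). For elliptic surfaces this follows from Noether's formula. Arakelov inequalities go in the opposite direction: they bound $\deg D_{\rm mod}$ by the genus and the number of singular fibers.

(3) Some log resolution $Y$ of $(X,\De)$ carries a nef and big $\Qq$-divisor $N$ whose Seshadri constant at a very general point is at least $1$, such that $\vol(K_Y+N)\leq C\cdot\Ivol(K_X+\De)$ (see Theorem \ref{thm: polarization}). This is a substitute for birational boundedness, which fails already for K3 surfaces. The denominators of $N$ cannot be bounded, but they play no role in (1) and (2).

The closest earlier arguments are those of \cite{OAI26b, HLS26} for varieties with trivial canonical divisor. From them we take the plan of combining a Seshadri bound with a Hodge norm estimate near the diagonal, the analytic Lemma \ref{le: norms}, and the use of \cite{CP19} to control determinants over the base of a fibration. The link between small Seshadri constants and fibrations goes back to \cite{EKL95, HK03, Nak05}. Two further ingredients are needed when the canonical class is not trivial. First, we enlarge a divisor along the fibers without enlarging it along the base, by subtracting the class of largest volume that comes from the base (see Lemma \ref{le: enlarge}). Second, we use Wronskians to obtain a diagonal estimate which holds on every smooth projective variety and is linear in the volume (see Theorem \ref{thm: diagonal}).

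We do not prove the effective adjunction conjecture itself. As far as we know, it remains open from relative dimension three on.

Section \ref{sec: preliminaries} fixes notation and lists the results we quote. Section \ref{sec: fibrations} compares multiplicities and volumes along a fibration. We prove (3) in Section \ref{sec: polarization}, (1) in Section \ref{sec: Hodge}, and (2) in Section \ref{sec: application}.

\section{Preliminaries}\label{sec: preliminaries}

\subsection{Notation and conventions}\label{subsec: notation}

We fix a positive integer $n$ and a set $I\subset(0,1]\cap\Qq$ satisfying the descending chain condition (DCC). The notation $\De\in I$ refers to the non-zero coefficients of $\De$. The letter $C$ stands for a positive constant depending only on $n$ and $I$, which may change from line to line. If $\kappa=\kappa(K_X+\De)\geq 0$, then
\[
\Ivol(K_X+\De)=\limsup_{m\to\infty}\frac{\kappa!\,h^0(X,\lfloor m(K_X+\De)\rfloor)}{m^\kappa}.
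\]
In particular $\Ivol=1$ when $\kappa=0$.

For $\Rr$-Cartier classes, $A\preceq A'$ means that $A'-A$ is pseudo-effective. We often use the same letter for a nef class and its pullback. If $\pi:Y\to X$ is a birational morphism of smooth projective varieties and $N$ is nef on $Y$, then $N\preceq\pi^*\pi_*N$ by the negativity lemma. We freely use Fujita approximation, the Khovanskii--Teissier inequalities, and the concavity of $\vol^{1/\dim}$ on the big cone \cite{Laz04}.

Let $V$ be a projective variety of dimension $k\geq1$. Let $\sigma$ be the blow-up of a very general point $x\in V$, with exceptional divisor $E_x$. For $A$ pseudo-effective, respectively nef, put
\[
\gamma(A)=\max\{t\mid\sigma^*A-tE_x\succeq0\},\qquad \ep(A)=\max\{t\mid\sigma^*A-tE_x\text{ is nef}\}.
\]
Put $\gamma=0$ on a point. If $A$ is a big $\Qq$-divisor, then $\gamma(A)$ is the supremum of $\mult_xA'$ over effective $A'\sim_\Qq A$. The following facts are standard. We have $\ep(A)^k\leq\vol(A)\leq\gamma(A)^k$, and $\gamma(A)\leq A\cdot L^{k-1}$ if $L$ is nef with $\ep(L)\geq1$. The function $\gamma$ is homogeneous, monotone for $\preceq$, and continuous on the big cone. It does not decrease under surjective pullback. The function $\ep$ does not decrease under generically finite pullback, or under restriction to a positive dimensional subvariety through a very general point. Both are unchanged by birational pullback.

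A \emph{fibration} of a smooth projective variety $X$ is a dominant rational map $f:X\dto B$ with geometrically irreducible generic fiber. Here $B$ is smooth and projective, and is considered up to birational equivalence. A fibration $h$ \emph{refines} $f$ if $f$ factors through $h$. Choose a resolution $\pi:Y\to X$ on which $f$ is a morphism $f_Y$. By a fiber of $f$ we mean a fiber of $f_Y$. We set
\[
f^*=\pi_*f_Y^*:N^1(B)_\Rr\to N^1(X)_\Rr,\qquad\gamma_f(N)=\gamma(N|_F),
\]
where $N$ is nef on $Y$ and $F$ is a very general fiber. The model $B$ is called \emph{high} if every prime divisor of $X$ dominates $B$ or a divisor of $B$. High models exist by flattening. If $B$ is high and $\mu:B'\to B$ is a higher model, then $B'$ is high, and a class $A$ on $B'$ has the same pullback to $X$ as $\mu_*A$.

For a smooth projective variety $Y$ of dimension $k$, let
\[
T(Y)=\{\alpha\in H^k(Y,\Qq)\mid\alpha|_S=0\text{ for every Zariski closed }S\subsetneq Y\},\quad r(Y)=\dim T(Y).
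\]
By \cite[8.2.7, 8.2.8]{Del74}, $T(Y)$ is the orthogonal complement of the classes supported on divisors. It is a birationally invariant Hodge substructure, and its complexification contains $H^{k,0}(Y)$. Its elements vanish on hyperplane sections, so they are primitive for every ample class. We call $r(Y)$ the \emph{Hodge rank}. For a singular variety it is computed on a resolution.

\begin{lemma}\label{le: invariance}
In a smooth projective family over a smooth variety, $T(Y_t)$ is invariant under monodromy for very general $t$.
\end{lemma}

\begin{proof}
Take $t$ generic over a countable algebraically closed field of definition $k_0$. There is a closed subset $S\subsetneq Y_t$ such that $T(Y_t)$ is the kernel of restriction to $S$. Moving $S$ in a topologically trivial family and then adding its conjugates, we can assume that $S$ is defined over $k_0(t)$. Then $S$ spreads out over the base. The kernels of restriction form a local subsystem on a Zariski open neighborhood of $t$, whose fundamental group surjects onto that of the base.
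\end{proof}

\subsection{Canonical bundle formula}\label{subsec: cbf}

By a \emph{klt-trivial fibration} we mean here a contraction $f:(X,\De)\to Z$ of relative dimension $d\geq1$, where $(X,\De)$ is a projective klt pair, $\De$ is a $\Qq$-divisor, and $K_X+\De\sim_\Qq f^*L$. Then $L\sim_\Qq K_Z+D_{\rm div}+D_{\rm mod}$. The coefficient of a prime divisor $P$ in $D_{\rm div}$ is $1$ minus the log canonical threshold of $f^*P$ over the generic point of $P$. If $Z$ is a curve, then $\deg D_{\rm mod}\geq0$ \cite{Amb04}.

Let $\iota$ be the least positive integer such that $\iota(K_X+\De)\sim0$ on the generic fiber. Write $K_X=\di(\omega_0)$ for a rational top form $\omega_0$. There are $\psi\in\Cc(X)$ and a $\Qq$-divisor $L'\sim_\Qq L$ with
\begin{equation}\label{eq: psi}
K_X+\De+\tfrac1\iota\di(\psi)=f^*L'.
\end{equation}
Let $X'$ be a smooth projective model of $\Cc(X)(\psi^{1/\iota})$ lying over $X$. The morphism $f':X'\to Z$ has connected fibers, and it is smooth over a smooth dense open set $Z^\circ$. On each fiber over $Z^\circ$, the form $\psi^{1/\iota}\omega_0$ determines a line of holomorphic $d$-forms. Because $\De$ is effective, this line is the whole $(d,0)$-part of an eigenspace of the Galois group. By \cite[1.13]{Del87}, these lines lie in a unique irreducible local subsystem
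\[
\Vv_f\subset R^df'_*\Cc|_{Z^\circ}.
\]
They form the Hodge line bundle whose canonical extension gives $D_{\rm mod}$. A different choice of $\psi$ twists $\Vv_f$ by a local system of rank one.

\begin{definition}\label{def: monodromy divisor}
The \emph{monodromy divisor} $\Sigma_f$ is the sum of the prime divisors of $Z$ around which the local monodromy of $\Vv_f$ is not a scalar. It is defined in the same way on any normal birational model of $Z$. It depends only on the crepant birational class of the generic fiber.
\end{definition}

For a non-isotrivial minimal elliptic surface, $\Sigma_f$ records the singular fibers other than those of types ${}_mI_0$ and $I_0^*$.

\subsection{A collection of relevant results}\label{subsec: results}

\begin{theorem}\label{thm: known}
There is an integer $m_0=m_0(n,I)$ with the following property. Let $(X,\De)$ be a projective klt pair of dimension at most $n$, with $\De\in I$ and $K_X+\De$ pseudo-effective. Then
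\begin{enumerate}
\item $(X,\De)$ has a good minimal model,
\item $|\lfloor m_0(K_X+\De)\rfloor|$ is non-empty and defines the Iitaka fibration, and
\item if $K_X+\De\sim_\Qq0$, then $m_0(K_X+\De)\sim0$.
\end{enumerate}
\end{theorem}

Part (1) is due to OpenAI and to Hu, Ji and Liu (see \cite[\S1]{HLS26}). Parts (2) and (3) are \cite[Corollaries 1.2 and 1.5]{HLS26}; see also \cite{OAI26a}.

\begin{theorem}[{\cite[Theorem 1.3]{HMX14}}]\label{thm: HMX}
There is $\delta_0=\delta_0(n,I)\in(0,1]$ such that $\vol(K_F+\De_F)\geq\delta_0$ for every projective lc pair $(F,\De_F)$ with $1\leq\dim F\leq n$, $\De_F\in I\cup\{1\}$ and $K_F+\De_F$ big.
\end{theorem}

\begin{theorem}[{Weak positivity, see \cite[Theorem 1.1]{Fuj17}}]\label{thm: weak positivity}
Let $g:Y\to B$ be a contraction of smooth projective varieties. Let $(Y,\De)$ be lc with $m\De$ integral, and put $\mathcal V=g_*\Oo_Y(m(K_{Y/B}+\De))$. For every ample divisor $A$ on $B$ and every positive integer $a$, there is a positive integer $l$ such that $(\Sym^{al}\mathcal V)^{**}\otimes\Oo_B(lA)$ is generically generated by global sections.
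\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{CP19}}]\label{thm: CP}
Let $(X,\De)$ be a projective log smooth lc pair with rational coefficients and $K_X+\De\succeq0$. Then $c_1(\mathcal G)\preceq K_X+\De$ for every subsheaf $\mathcal G\subset\Omega^1_X$.
\end{theorem}

The statement in \cite{CP19} is that quotients of the orbifold cotangent sheaf on an adapted cover have non-negative degree on the pullback of every movable class. The form above follows by taking the quotient by the saturation of the pullback of $\mathcal G$, and using \cite{BDPP13}.

\begin{lemma}\label{le: tensor}
Let $\mathcal Q$ be a torsion-free sheaf on a smooth projective variety. Let $P\succeq0$ be such that $c_1(\mathcal G)\preceq P$ for all $\mathcal G\subset\mathcal Q$. Then $c_1(\mathcal G)\preceq j\rank(\mathcal G)P$ for all $\mathcal G\subset(\mathcal Q^{\otimes j})^{**}$.
\end{lemma}

\begin{proof}
For a movable curve class $\xi$, the maximal $\xi$-slope of $\mathcal Q$ is at most $P\cdot\xi$. Maximal slopes add under tensor products \cite[Theorem 4.2]{GKP16}. Now apply \cite{BDPP13}.
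\end{proof}

\begin{lemma}\label{le: minus K}
Let $H$ be a nef $\Qq$-divisor with $\ep(H)\geq1$ on a smooth projective variety $B$ of dimension at most $n$. Then $-K_B\preceq2nH$.
\end{lemma}

\begin{proof}
Otherwise $B$ is covered by curves on which $K_B+2nH$ is negative \cite{BDPP13}. By \cite[Theorem 5]{MM86}, a very general point then lies on a rational curve of $H$-degree less than $1$. This contradicts $\ep(H)\geq1$.
\end{proof}

\begin{lemma}[{\cite{EKL95}, \cite[Proposition 5.2.13]{Laz04}}]\label{le: EKL}
Let $Y$ and $T$ be smooth varieties with $T$ affine, and let $L$ be a line bundle on $Y$. Let $V\subset V'\subset Y\times T$ be subvarieties such that $V'$ dominates $Y$. For every $E\in|{\rm pr}_1^*L|$ there is $E'\in|{\rm pr}_1^*L|$ with $V'\not\subset\Supp E'$ and $\mult_VE'\geq\mult_VE-\mult_{V'}E$.
\end{lemma}

On a compact K\"ahler manifold $(M,\omega)$, let $\|u\|_\omega$ be the $L^2$-norm of the harmonic representative of a class $u$. It is the least $L^2$-norm of a closed representative. If $\dim M=k\geq2$ and $e$ is a real $(1,1)$-class, the Hodge--Riemann relations give
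\begin{equation}\label{eq: norm}
\|e\|_\omega^2=-\frac{e^2\cdot\omega^{k-2}}{(k-2)!}+\frac{k\,(e\cdot\omega^{k-1})^2}{(k-1)!\,\omega^k}.
\end{equation}

\begin{lemma}[{\cite[Lemma 2.7]{HLS26}, after \cite{OAI26b}}]\label{le: norms}
Let $(M,\omega)$ be a compact K\"ahler manifold of dimension $2n$. Let $p:M\to Y$ be a surjective morphism onto a compact K\"ahler manifold $(Y,\alpha)$ of dimension $n$. Put $\eta=p^*\alpha$ and $\omega_R=\omega+R\eta$ for $R\geq1$, and let $\theta=1/\binom{2n}n$.
\begin{enumerate}
\item If $u\in H^{n,n}(M)$, then $\|u\|^2_{\omega_R}\leq|\int_Mu\cup\bar u|+\|[\omega_R]\cup u\|^2_{\omega_R}$.
\item If $z\in H^{n,n}(M)$ and $\int_M[\eta]^n\cup z=0$, then $\|z\|^2_{\omega_R}\leq R^{n-\theta}\|z\|^2_{\omega_1}$.
\item If $e$ is a real $(1,1)$-class whose restriction to a general fiber of $p$ has squared $\omega$-norm at most $c$, then $\|e\cup[\eta]^n\|^2_{\omega_R}\leq\frac{(2n)!}{n!}\,c\,R^{-n}\int_Y\alpha^n$.
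\end{enumerate}
\end{lemma}

\section{Multiplicities and volumes along a fibration}\label{sec: fibrations}

The first lemma is in the spirit of \cite{HK03, Nak05} and \cite[Lemma 3.2]{HLS26}. We need it with no assumption on the canonical class.

\begin{lemma}\label{le: small fibers}
Let $N$ be a nef and big $\Qq$-divisor on a smooth projective variety $Y$ with $1\leq\dim Y\leq n$, and let $t>\ep(N)$. Then $Y$ has a fibration $h$ with positive dimensional fibers such that $\gamma_h(N)\leq nt$.
\end{lemma}

\begin{proof}
There is an irreducible family of pointed integral curves $(\Gamma_s,y_s)$ with $N\cdot\Gamma_s<t\mult_{y_s}\Gamma_s$, such that $s\mapsto y_s$ is dominant and generically finite. Call $\Gamma_s$ a \emph{short curve at $y_s$}. We construct a family of flags of subvarieties
\[
\{y_\tau\}=V^0_\tau\subset V^1_\tau\subset\dots\subset V^d_\tau,\qquad\dim V_\tau^i=i,\quad\tau\in T,
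\]
with $\tau\mapsto y_\tau$ dominant and generically finite. Start with $T=Y$. Suppose that some short curve at a general point of $V^i_\tau$ is not contained in $V^i_\tau$. As the point moves in $V_\tau^i$, this curve sweeps out a variety of dimension $i+1$ containing $V^i_\tau$. After a generically finite base change of $T$, this defines $V^{i+1}_\tau$. The process stops at some $d\in[1,n]$.

Let $\tau$ be general, let $y$ be a general point of $V^d_\tau$, and let $y_{\tau'}=y$. We claim that $V^i_{\tau'}\subset V^d_\tau$ for all $i$. Assume this for $i$. As $V^i_{\tau'}$ contains $y$, its general point lies in the open subset of $V^d_\tau$ at whose points all short curves lie in $V^d_\tau$. This gives the claim for $i+1$. Hence $V^d_\tau=V^d_{\tau'}$ depends only on $y$, and the $V^d_\tau$ are the fibers of a fibration $h$.

Let $F$ be a resolution of a very general fiber. The flags starting on this fiber end with it, and we take their strict transforms on $F$. Suppose that $\gamma(N|_F)>dt$. Then for some $k$ there is a family of divisors $E_\tau\in|kN|_F|$ with $\mult_{y_\tau}E_\tau>kdt$. Let $\mu_i$ be the multiplicity of a general $E_\tau$ along $V^i_\tau$. By Lemma \ref{le: EKL}, some member of $|kN|_F|$ has multiplicity at least $\mu_i-\mu_{i+1}$ along $V^i_\tau$ and does not contain $V^{i+1}_\tau$. Intersecting it with a general one of the short curves which sweep out $V^{i+1}_\tau$, we get $\mu_i-\mu_{i+1}<kt$. Since $\mu_d=0$, this gives $\mu_0<kdt$, a contradiction.
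\end{proof}

Let $g:W\to B$ be a contraction of smooth projective varieties with general fiber $F$. Put $b=\dim B\geq1$ and $d=\dim F$. For a nef and big $\Qq$-divisor $N$ on $W$, its \emph{average} is
\[
\av N=\frac{g_*(N^{d+1})}{(d+1)\,N^d\cdot F}\in N^1(B)_\Qq.
\]
This class is big, because $N\succeq g^*A$ for a small ample class $A$. By flattening, we can pass to higher models such that $N$ is pulled back from a birational model of $W$ which is flat over $B$. On such models $\av N$ is nef and commutes with base change, and it pushes forward to the original average. If $N$ is ample, the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{eq: GRR}
\av N=\lim_{k\to\infty}\frac{c_1(g_*\Oo_W(kN))}{k\cdot\rank g_*\Oo_W(kN)},
\end{equation}
where $k$ runs through sufficiently divisible integers.

\begin{lemma}\label{le: average}
In the above setting,
\begin{enumerate}
\item $\vol(N)\leq(d+1)^b\,(N^d\cdot F)\vol\av N$, and
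\item $\gamma(N)\leq\gamma_g(N)+(d+1)\gamma(\av N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we can assume that $\av N$ is nef, since push-forward does not decrease volumes. The positive numbers $a_i=N^{d+i}\cdot g^*\av N^{b-i}$ form a log-concave sequence with $a_0=(N^d\cdot F)\vol\av N$ and $a_1=(d+1)a_0$. Thus $a_b\leq(d+1)^ba_0$.

For (2), let $x$ be a very general point, $F$ the fiber through $x$, and $E\in|kN|$. Put $k\mu=\mult_FE$. The normal bundle of $F$ is trivial. So the leading term of $E$ along $F$ gives a non-zero section of $kN|_F$ vanishing at $x$ to order at least $\mult_xE-k\mu$. Hence $\frac1k\mult_xE\leq\mu+\gamma_g(N)$. Now blow up $g(x)\in B$, with exceptional divisor $E_0$, and blow up $F\subset W$. Then $N-\mu g^*E_0\succeq0$. Multiplying by $N^d$ and pushing forward gives $(d+1)\av N-\mu E_0\succeq0$. Therefore $\mu\leq(d+1)\gamma(\av N)$.
\end{proof}

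\begin{lemma}\label{le: determinant}
Let $(X,\De)$ be as in Theorem \ref{thm: CP}. Let $h:X\dto W$ be a fibration, and let $g:W\to B$ and $N$ be as above. Assume that $B$ is high for $f=g\circ h$. Then $P=K_X+\De-f^*K_B$ is pseudo-effective, and
\[
f^*\av N\preceq h^*N+\gamma_g(N)P.
\]
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the saturation of $f^*\Omega^1_B$ in $\Omega_X^1$, and let $\mathcal Q=\Omega^1_X/\mathcal K$. We have $c_1(\mathcal K)\succeq f^*K_B$. Apply Theorem \ref{thm: CP} to $\mathcal K$ and to preimages of subsheaves of $\mathcal Q$. It shows that $P\succeq0$, and that $c_1(\mathcal G)\preceq P$ for all $\mathcal G\subset\mathcal Q$.

By continuity we can assume that $N$ is ample. Let $\mathcal V=g_*\Oo_W(kN)$. As $B$ is high, there is an open set $X^\circ\subset X$ with complement of codimension at least two on which $h$ is a morphism, $\mathcal Q$ is locally free, and $f$ maps into the locally free locus of $\mathcal V$. On $X^\circ$, filter $f^*\mathcal V$ by the subsheaves $\mathcal V^j$ of sections whose derivatives of order less than $j$ along the fibers of $f$ vanish. Taking derivatives of order $j$ gives injections
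\[
\mathcal V^j/\mathcal V^{j+1}\hookrightarrow\mathcal Q^{\otimes j}\otimes h^*\Oo_W(kN).
\]
At a very general point $x$, the fiber of $\mathcal V^j$ consists of the sections of $kN$ on $g^{-1}(f(x))$ which vanish to order at least $j$ at $h(x)$. So $\mathcal V^j=0$ for $j>k\gamma_g(N)$. By Lemma \ref{le: tensor},
\[
f^*c_1(\mathcal V)\preceq k\rank(\mathcal V)\big(h^*N+\gamma_g(N)P\big).
\]
The claim follows from \eqref{eq: GRR}.
\end{proof}

\section{Polarizations of bounded volume}\label{sec: polarization}

\begin{theorem}\label{thm: polarization}
There is a constant $C=C(n,I)$ with the following property. Let $(X,\De)$ be a projective klt pair of dimension $n$ with $\De\in I$ and $\kappa(K_X+\De)\geq0$. Then there are a log resolution $\pi:Y\to X$ and a nef and big $\Qq$-divisor $N$ on $Y$ such that
\[
\ep(N)\geq1\quad\text{and}\quad\vol(K_Y+\Lambda+N)\leq C\cdot\Ivol(K_X+\De).
\]
Here $\Lambda$ is the reduced divisor consisting of $\Supp\pi_*^{-1}\De$ and the exceptional divisors.
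\end{theorem}

Pass to a log resolution, and give the exceptional divisors coefficient $1-1/m$ with $m\gg0$. This does not change the Iitaka volume, and $I\cup\{1-1/m\mid m\geq2\}$ is a DCC set. So for the rest of this section $(X,\De)$ is log smooth and klt, and $K=K_X+\De$ is pseudo-effective. All bases of fibrations of $X$ are taken to be high.

We will build $N$ along a tower of fibrations. For a fibration $f:X\dto B$ and a big class $D$ on $X$, define
\[
\begin{split}
\Gamma_f(D)&=\sup\{\gamma_f(N)\mid N\text{ is a nef $\Qq$-divisor on a model }\pi:Y\to X,\ \pi_*N\preceq D\},\\
v_f(D)&=\sup\{\vol(A)\mid A\in N^1(B)_\Rr,\ f^*A\preceq D\},\\
V_f(D)&=\sup\{v_h(D)\mid h\text{ refines }f\}.
\end{split}
\]
If $B$ is a point, we set $v_f(D)=1$. Thus $\Gamma_f$ measures $D$ along the fibers, and $v_f$ measures it along the base.

The number $v_f(D)$ does not depend on the high model $B$. By Fujita approximation, it can be computed using nef and big $\Qq$-divisors on higher models of $B$. Taking $h$ to be the identity shows that $\vol(D)\leq V_f(D)$. The function $\Gamma_f$ is finite, because $\pi_*N\preceq D$ implies $N\preceq\pi^*D$. It is monotone and homogeneous, hence continuous on the big cone.

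\begin{definition}
The pair $(f,D)$ is \emph{admissible} if $D$ is big and $D\succeq K+f^*H$ for some nef $\Qq$-divisor $H$ with $\ep(H)\geq1$ on a model of $B$. If $B$ is a point, we take $H=0$.
\end{definition}

\begin{lemma}\label{le: refinements}
If $(f,D)$ is admissible, then $V_f(D)\leq C\,(1+\Gamma_f(D))^n\,v_f(D)$.
\end{lemma}

\begin{proof}
Put $\Gamma=\Gamma_f(D)$. Let $h:X\dto W$ refine $f$, and let $N$ be a nef and big $\Qq$-divisor on $W$ with $h^*N\preceq D$. We can assume that $g:W\to B$ is a morphism. Then $\gamma_g(N)\leq\Gamma$. If $B$ is a point, then $\vol(N)\leq\Gamma^{\dim W}$. Otherwise Lemma \ref{le: minus K} gives $K-f^*K_B\preceq2nD$, and Lemma \ref{le: determinant} gives $f^*\av N\preceq(1+2n\Gamma)D$. By Lemma \ref{le: average} (1),
\[
\vol(N)\leq(d+1)^b\,\Gamma^d\,(1+2n\Gamma)^b\,v_f(D),
\]
where $b=\dim B$ and $b+d=\dim W\leq n$.
\end{proof}

The next lemma is the main step.

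\begin{lemma}\label{le: enlarge}
Let $(f,D)$ be admissible with $\dim B<n$. Then there is an admissible pair $(f,D')$ with $\Gamma_f(D')\geq1$ and $V_f(D')\leq C\,V_f(D)$.
\end{lemma}

\begin{proof}
Put $c_0=\delta_0/2$, with $\delta_0$ as in Theorem \ref{thm: HMX}. As we can multiply $D'$ by $1/c_0$, it is enough to achieve $\Gamma_f(D')\geq c_0$. So assume that $\Gamma_f(D)<c_0$. We will find a class $D''\succeq D$ with
\begin{equation}\label{eq: goal}
\Gamma_f(D'')\geq c_0\quad\text{and}\quad v_f(D'')\leq C\,v_f(D).
\end{equation}
Then some $D'$ on the segment from $D$ to $D''$ has $\Gamma_f(D')=c_0$. Since $D\preceq D'\preceq D''$, Lemma \ref{le: refinements} finishes the proof. If $B$ is a point, a large multiple of $D$ satisfies \eqref{eq: goal}. Assume that $b=\dim B\geq1$, and put $v=v_f(D)\geq\vol(H)\geq1$.

\medskip

\noindent Step 1. The supremum $v$ is attained. Indeed, let $N$ be nef on a higher model $\mu:B'\to B$, with pullback to $X$ at most $D$. Then $N\preceq D$ on a common resolution. Intersecting with $A_B^{b-1}\cdot A_X^{n-b}$, for fixed ample divisors on $B$ and $X$, bounds $\mu_*N\cdot A_B^{b-1}$. So the classes $\mu_*N$ lie in a compact subset of the pseudo-effective cone. A suitable limit $A_0$ of them has $f^*A_0\preceq D$ and $\vol(A_0)=v$. Put
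\[
\Theta=D-f^*A_0\succeq0.
\]
Let $a>0$ and $k\geq0$. If $A$ is big and $f^*A\preceq aD+k\Theta$, then $f^*(A+kA_0)\preceq(a+k)D$. By concavity,
\[
\vol(A)^{1/b}+kv^{1/b}\leq\vol(A+kA_0)^{1/b}\leq(a+k)v^{1/b}.
\]
Therefore
\begin{equation}\label{eq: base fixed}
v_f(aD+k\Theta)\leq a^bv\quad\text{for all }k\geq0.
\end{equation}

\medskip

\noindent Step 2. Suppose that $\Theta$ is not numerically equivalent to its negative part $N_\sigma(\Theta)$. By \cite[V.1.11]{Nak04}, there is an ample divisor $A$ with $h^0(\lfloor k\Theta\rfloor+A)\to\infty$. After adding a very ample divisor to $A$, these linear systems are birational, so the degrees of their images tend to infinity. As $D$ is big, $\vol(D+k\Theta)\to\infty$. By Lemma \ref{le: refinements} and \eqref{eq: base fixed}, $\Gamma_f(D+k\Theta)\to\infty$. Thus $D''=D+k\Theta$ satisfies \eqref{eq: goal} for $k\gg0$.

\medskip

\noindent Step 3. In the remaining case, $\Theta$ is numerically equivalent to an effective $\Rr$-divisor. Let $S$ be its reduced support, which may be zero. Then $S\preceq k\Theta$ for $k\gg0$. Let $\pi:Y\to X$ be a log resolution of $(X,\De+S)$ on which $f$ is a morphism $f_Y$, with very general fiber $F$. Let $G$ be the sum of $\pi_*^{-1}S$ and the exceptional divisors. Since $D=\Theta+f^*A_0$, we have $\pi^*D\preceq f_Y^*A_0+k'G$ for some $k'>0$. So $G|_F$ is big.

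Let $\De'$ be the coefficientwise maximum of $G$ and $\pi_*^{-1}\De$. Because $(X,\De)$ is klt, $K_Y+\De'-\pi^*K$ is effective with support $G$. Hence $K_F+\De'|_F$ is big, and its volume is at least $\delta_0$ by Theorem \ref{thm: HMX}. For some sufficiently divisible $m$, a member of $|m(K_F+\De'|_F)|$ therefore has multiplicity at least $c_0m$ at a very general point.

Apply Theorem \ref{thm: weak positivity} to $f_Y$ and $\De'$, with $a$ so large that $A/(am)\preceq H$. Divisors of $Y$ whose image in $B$ has codimension at least two are exceptional over $X$. So we obtain a linear system on $X$ in the class
\[
alm\Big(K_X+\pi_*\De'-f^*K_B+\frac1{am}f^*A\Big).
\]
Up to a fixed divisor, its restriction to $F$ contains the $al$-th multiple of every member of $|m(K_F+\De'|_F)|$. Let $alm\cdot N$ be its free part on a higher model. Then $\gamma_f(N)\geq c_0$. By Lemma \ref{le: minus K}, the push-forward of $N$ to $X$ is
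\[
\preceq K+S+(2n+1)f^*H\preceq(2n+1)D+k\Theta=:D''.
\]
By \eqref{eq: base fixed}, $D''$ satisfies \eqref{eq: goal}.
\end{proof}

\begin{lemma}\label{le: refine}
Let $(f,D)$ be admissible with $\Gamma_f(D)\geq1$. Then $f$ has a refinement $h:X\dto W$ with $\dim W>\dim B$ such that $(h,CD)$ is admissible.
\end{lemma}

\begin{proof}
Choose a nef $\Qq$-divisor $N_1$ on a model $\pi:Y\to X$ with $\pi_*N_1\preceq2D$ and $\gamma_f(N_1)\geq1$. Let $N$ be the sum of $N_1$, $f_Y^*H$ and the pullback of a small ample $\Qq$-divisor on $X$. Then $N$ is nef and big, and $\pi_*N\preceq4D$.

Put $t_i=(5n^3)^{i-n-1}<1$ for $0\leq i\leq n$. Let $d$ be the largest integer for which there is a fibration $h:X\dto W$ with $d$-dimensional fibers and $\gamma_h(N)\leq t_d$. The identity shows that $d$ exists. Let $F'$ be a very general fiber of $h$. If $f(F')$ were not a point, then $\gamma(N|_{F'})\geq\gamma(H|_{f(F')})\geq\ep(H)\geq1$. So $h$ refines $f$. Since $\gamma_f(N)\geq1$, the two fibrations are different. Thus $\dim W>\dim B$ and $d<n$.

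Choose a high model $W$ on which $\av N$ is nef and commutes with base change. Put $s=4nt_d$. We claim that $\ep(\av N)\geq s$. If not, Lemma \ref{le: small fibers} gives a fibration $g$ of $W$ with positive dimensional fibers and $\gamma_g(\av N)\leq ns$. Lemma \ref{le: average} (2), applied over a very general fiber of $g$, yields
\[
\gamma_{g\circ h}(N)\leq t_d+(d+1)ns\leq(1+4n^3)t_d\leq t_{d+1}.
\]
This contradicts the maximality of $d$.

By Lemma \ref{le: minus K}, $-K_W\preceq(2n/s)\av N$. Apply Lemma \ref{le: determinant} to $X\dto Y\to W$, after replacing $Y$ by a higher model. We get
\[
h^*\av N\preceq4D+t_d(K-h^*K_W)\preceq5D+\tfrac12h^*\av N.
\]
Hence $H'=\av N/s$ satisfies $\ep(H')\geq1$ and $K+h^*H'\preceq(1+10/s)D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: polarization}]
Let $f$ be the Iitaka fibration of $K$, and let $\kappa=\kappa(K)$. By Theorem \ref{thm: known} (2), the moving part of $|\lfloor m_0K\rfloor|$ comes from a free divisor $H$ defining a birational morphism on a model of the base. So $f^*H\preceq m_0K$, and $\ep(H)\geq1$ if $\kappa>0$. For $A$ ample and $\delta>0$, the class $D=(m_0+1)K+\delta A$ makes $(f,D)$ admissible.

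Let $X_{\min}$ be a good minimal model, and let $A'$ be very ample on it. On a common resolution $K\sim_\Qq L+E$, where $L$ is pulled back from an ample $\Qq$-divisor on the log canonical model and $E$ is exceptional over $X_{\min}$. We have $L^\kappa=\Ivol(K)$. Let $N$ be nef on a model of $X$ with push-forward at most $D$, so that $N\preceq D$ there. If $\kappa<n$, intersecting with $A'^{n-\kappa-1}$ on a very general fiber gives $\gamma_f(N)=O(\delta)$. If $\kappa>0$ and $N$ comes from a model of the base, intersecting with $L^{\kappa-1}\cdot A'^{n-\kappa}$ gives
\[
N\cdot L^{\kappa-1}\leq(m_0+1)L^\kappa+O(\delta).
\]
The error terms do not depend on $N$. For small $\delta$ we conclude that $\Gamma_f(D)\leq1$ and, by the Khovanskii--Teissier inequality, that $v_f(D)\leq(m_0+2)^\kappa\Ivol(K)$. Lemma \ref{le: refinements} gives $V_f(D)\leq C\Ivol(K)$.

Now apply Lemma \ref{le: enlarge} and Lemma \ref{le: refine} alternately. Each round increases the dimension of the base and multiplies $V_f(D)$ by at most $C$. After at most $n$ rounds, $f$ is birational. So there is a nef $\Qq$-divisor $N$ with $\ep(N)\geq1$ on a log resolution $\pi:Y\to X$ such that
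\[
\vol(K+\pi_*N)\leq C\Ivol(K).
\]
By Lemma \ref{le: minus K}, $\De=K-K_X\preceq K+2n\pi_*N$. The coefficients of $\De$ are at least $\min I>0$. Therefore $\pi_*(K_Y+\Lambda+N)\preceq C(K+\pi_*N)$, and the theorem follows.
\end{proof}

\section{Hodge ranks and Iitaka volumes}\label{sec: Hodge}

\begin{theorem}\label{thm: main}
There is a constant $C=C(n,I)$ with the following property. Let $(X,\De)$ be a projective klt pair of dimension $n$ with $\De\in I$ and $\kappa(K_X+\De)\geq0$. Let $q:X'\to X$ be a finite surjective morphism from a normal variety, which is \'etale over $X_{\rm reg}\setminus\Supp\De$. Then
\[
r(X')\leq C\cdot\deg q\cdot\Ivol(K_X+\De).
\]
In particular, $r(X)\leq C_n\Ivol(K_X)$ for every smooth projective $n$-fold $X$ with $\kappa(X)\geq0$.
\end{theorem}

It follows from Theorem \ref{thm: polarization} and the estimate below.

\begin{theorem}\label{thm: diagonal}
Let $Y$ be a smooth projective variety of dimension $n$, and let $N$ be a nef $\Qq$-divisor on $Y$ with $\ep(N)\geq1$. Then
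\[
r(Y)\leq C_n\cdot\vol(K_Y+(2n+1)N),
\]
where $C_n$ depends only on $n$.
\end{theorem}

\begin{proof}
The case $n=1$ is clear, so assume $n\geq2$. In this proof $C$ depends only on $n$. Put $P=K_Y+(2n+1)N$, $v=\vol(P)$ and $r=r(Y)$. By Lemma \ref{le: minus K}, $N\preceq P$, so $v\geq1$. Replacing $Y$ by a higher model changes neither $v$ nor $r$. Apply Theorem \ref{thm: CP} with a general boundary $\Qq$-linearly equivalent to $2nN$ plus a small ample divisor. On every such model it gives
\begin{equation}\label{eq: subsheaves}
c_1(\mathcal G)\preceq P\quad\text{for all }\mathcal G\subset\Omega_Y^1.
\end{equation}
Let $p_1,p_2:Y\times Y\to Y$ be the projections, let $\mathfrak D$ be the diagonal, and put $c=1/(n+1)$.

\medskip

\noindent Step 1. We show that, on a higher model, there are an ample $\Qq$-divisor $L$ and a dense open set $U$ such that $L\preceq8P$, $L^n\geq v/2$, and the following holds for $G_0=p_1^*L+p_2^*L$ and all sufficiently divisible $m$:
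\begin{itemize}
\item[$(*)$] the sections of $mG_0$ vanishing to order at least $cm$ along $\mathfrak D$ have no common zero on $(U\times U)\setminus\mathfrak D$.
\end{itemize}

Let $N_1\preceq6P$ be the sum of $5N$ and a small ample $\Qq$-divisor. Its Seshadri constant is greater than $4$ at every point of a dense open set $U$. Take $k\geq n$ with $kN_1$ Cartier, and put $A=K_Y+kN_1$. By Kawamata--Viehweg vanishing, $H^0(Y,A)$ generates the $(k-1)$-jets at any two distinct points of $U$ simultaneously. Let $J$ be the bundle of $(k-1)$-jets of $A$, and let $\rho$ be its rank. Then
\[
\frac{c_1(J)}{\rho k}=N_1+\Big(\frac1k+\frac{k-1}{k(n+1)}\Big)K_Y\preceq7P.
\]
Any $\rho$ sections of $A$ have a Wronskian, which is a section of $\det J$. Any $2\rho$ sections $s_i$ have a two-point Wronskian
\[
w(x,y)=\det\big(\partial^\alpha s_i(x)\ \big|\ \partial^\alpha s_i(y)\big)_{1\leq i\leq 2\rho,\ |\alpha|<k},
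\]
which is a section of $p_1^*\det J\otimes p_2^*\det J$. These sections have no common zero on $(U\times U)\setminus\mathfrak D$. For fixed $x$, after a linear change of the $s_i$ we can assume that $\rho$ of them vanish to order at least $k$ at $x$. The matrix is then block triangular. So $w(x,\cdot)$ vanishes at $x$ to order at least
\[
\sum_{|\alpha|<k}(k-|\alpha|)=\rho k-\frac{\rho n(k-1)}{n+1}\geq c\rho k.
\]

Pass to a higher model on which the moving part $\rho kL_1$ of the system spanned by the ordinary Wronskians is free, and on which there is an ample $\Qq$-divisor $L_2\preceq P$ with $L_2^n\geq v/2$. Shrink $U$ so that the modification is an isomorphism over it. By Laplace expansion, every two-point Wronskian is a sum of products of ordinary ones. So it defines a section of $\rho k(p_1^*L_1+p_2^*L_1)$. Thus $L=L_1+L_2$ has the required properties.

\medskip

\noindent Step 2. Let $E=\Pp(\Omega^1_Y)$ be the exceptional divisor of the blow-up of $\mathfrak D$. We claim that
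\begin{equation}\label{eq: loss}
\vol(G_0)-\vol(G_0-cE)\leq Cv.
\end{equation}
Let $\zeta$ be the tautological class on $E$, so that $(G_0-tE)|_E=2L+t\zeta$. By \cite[Corollary C]{BFJ09}, the left side of \eqref{eq: loss} is at most $2n\int_0^c\vol(2L+t\zeta)\,dt$. Let $t\in(0,c)$ be rational with $2L+t\zeta$ big. Let $N'$ be the ample part of a Fujita approximation of $2L+t\zeta$. For divisible $l$, the direct image of $\Oo(lN')$ on $Y$ is a subsheaf of $\Sym^{lt}\Omega_Y^1\otimes\Oo_Y(2lL)$. By \eqref{eq: subsheaves}, Lemma \ref{le: tensor} and \eqref{eq: GRR}, we have $\av{N'}\preceq2L+tP\preceq17P$. The volume of $N'$ on a general fiber is at most $t^{n-1}\leq1$. So Lemma \ref{le: average} (1) gives $\vol(N')\leq n^n17^nv$, which proves \eqref{eq: loss}.

\medskip

\noindent Step 3. Let $\mathfrak b$ be the base ideal of the system in $(*)$. Let $M\to Y\times Y$ be a log resolution of $\mathfrak b$ obtained by blowing up centers over its zero locus. We keep the notation $p_1,p_2,G_0$ on $M$. Write $\mathfrak b\Oo_M=\Oo_M(-m\Phi)$, and put $G=G_0-\Phi$, which is nef. For $m$ large, \eqref{eq: loss} and Fujita approximation give
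\begin{equation}\label{eq: loss on M}
\Phi\cdot\sum_{i=0}^{2n-1}G_0^iG^{2n-1-i}=G_0^{2n}-G^{2n}\leq Cv.
\end{equation}
Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ consists of the components with image $\mathfrak D$. By $(*)$, each component of $\Phi_2$ fails to dominate one of the two factors. Let $M_x$ be the fiber of $p_1$ over a general point $x\in U$. On $M_x$, the divisor $\Phi_1$ is exceptional over $x$ and disjoint from $\Phi_2$. Put
\[
e=\Phi_1\cdot G^{n-1}\cdot M_x,\qquad e'=(G_0^n-G^n)\cdot M_x\geq e.
\]
Then $m^ne$ is the multiplicity at $x$ of the restriction of $\mathfrak b$ to $\{x\}\times Y$. This ideal is contained in $\mathfrak m_x^{cm}$, so $e\geq c^n$.

There is an effective exceptional $\Qq$-divisor $\Phi'$ on $M$ with $G_0-\Phi'$ ample. Replace $\Phi$ by $(1-\delta)\Phi+\delta\Phi'$ with $0<\delta\ll1$, and redefine $G,\Phi_i,e,e'$ accordingly. Now $G$ is ample and $e\geq c^n/2$. The inequality \eqref{eq: loss on M} and the statements about the supports of the $\Phi_i$ still hold. Since $G_0-p_1^*L$ is nef, \eqref{eq: loss on M} gives $e'L^n\leq Cv$. Hence
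\begin{equation}\label{eq: e}
c^n/2\leq e\leq e'\leq C.
\end{equation}

Let $\beta_L$ be a K\"ahler form in the class $L$, and $\beta$ one in the class $G$. Put $\beta_0=p_1^*\beta_L+p_2^*\beta_L$. We will use Lemma \ref{le: norms} with $p=p_1$, $\eta=p_1^*\beta_L$ and $\omega=\beta_0+\beta$.

\medskip

\noindent Step 4. Let $o\in H^{2n}(Y)$ be the class of a point, and put
\[
z=G_0^n-G^n-e'p_2^*o.
\]
Then $\int_M[\eta]^n\cup z=0$. We estimate $\|z\|_{\omega_1}$. By \eqref{eq: loss on M}, $\ell=\Phi\cdot\omega_1^{2n-1}\leq Cv$. Also $\ell\leq\omega_1^{2n}$, and
\[
-\Phi^2\cdot\omega_1^{2n-2}=\Phi\cdot(G-G_0)\cdot\omega_1^{2n-2}\leq\ell.
\]
So $\|\Phi\|_{\omega_1}^2\leq Cv$ by \eqref{eq: norm}. The class $G_0^n-G^n$ is represented by the wedge product of the harmonic form of $\Phi$ with $\sum_{i<n}\beta_0^i\wedge\beta^{n-1-i}$. The latter form has pointwise norm at most $C$, because $0\leq\beta_0,\beta\leq\omega_1$. The class $p_2^*o$ is represented by $p_2^*\beta_L^n/L^n$, and $\omega_1^{2n}\leq C(L^n)^2$. So $\|p_2^*o\|_{\omega_1}\leq C$. Altogether $\|z\|^2_{\omega_1}\leq Cv$, and Lemma \ref{le: norms} (2) gives
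\begin{equation}\label{eq: z}
\|z\|_{\omega_R}^2\leq CvR^{n-\theta}.
\end{equation}

\medskip

\noindent Step 5. By the Hodge--Riemann relations, $T(Y)_\Cc$ has a basis $\alpha_1,\dots,\alpha_r$ of classes of pure type such that $\int_Y\alpha_i\cup\bar\alpha_j=0$ for $i\neq j$, and $c_i=\int_Y\alpha_i\cup\bar\alpha_i$ has absolute value $1$. Put
\[
u=\sum_{i=1}^rc_i^{-1}\,p_1^*\alpha_i\cup p_2^*\bar\alpha_i\in H^{n,n}(M).
\]
Then $|\int_Mu\cup\bar u|\leq r$. As the $\alpha_i$ are primitive, $p_1^*L\cup u=p_2^*L\cup u=0$. By the definition of $T(Y)$, the class $u$ restricts to zero on every component of $\Phi_2$. On a component of $\Phi_1$ we have $p_1=p_2$, so $u$ restricts to $r\,p_1^*o$. Therefore $\Phi\cup u=r\,\Phi_1\cup p_1^*o$. It follows that
\[
\int_Mz\cup u=er\quad\text{and}\quad[\omega_R]\cup u=-\frac r{L^n}\,\Phi_1\cup[\eta]^n.
\]
On $M_x$ we have $\Phi_1\cdot\omega^{n-1}=e$, $\Phi_1^2\cdot\omega^{n-2}=-e$ and $\omega^n\geq L^n\geq1/2$. By \eqref{eq: norm} and \eqref{eq: e}, the restriction of $\Phi_1$ to $M_x$ has norm at most $C$. Lemma \ref{le: norms} (1) and (3) now give
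\[
\|u\|^2_{\omega_R}\leq r+\frac{Cr^2}{vR^n}.
\]
Together with \eqref{eq: z} and the Cauchy--Schwarz inequality, this yields
\[
e^2r^2\leq\|z\|^2_{\omega_R}\|u\|^2_{\omega_R}\leq CvR^{n}\,r+CR^{-\theta}r^2.
\]
By \eqref{eq: e}, we can choose $R$ depending only on $n$ such that the last term is at most $e^2r^2/2$. Then $r\leq C_nv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Take $Y$, $\Lambda$ and $N$ from Theorem \ref{thm: polarization}. Note that $K_Y+\Lambda\succeq0$. For later use, consider any finite cover $q_Y:Y'\to Y$ from a normal variety, whose branch divisor is contained in $\Lambda+\Lambda'$ for an effective integral divisor $\Lambda'$. Then $K_{Y'}\leq q_Y^*(K_Y+\Lambda+\Lambda')$. The pullback of $N$ to a resolution of $Y'$ has $\ep\geq1$. By Theorem \ref{thm: diagonal},
\begin{equation}\label{eq: covers}
r(Y')\leq C\cdot\deg q_Y\cdot\vol(K_Y+\Lambda+\Lambda'+N).
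\end{equation}
The theorem is the case where $Y'$ is the normalization of $Y$ in $\Cc(X')$ and $\Lambda'=0$.
\end{proof}

\begin{remark}
Let $X$ be the product of a curve of genus $g\geq2$, of $\kappa-1$ curves of genus two, and of an abelian variety. Then $r(X)\geq2h^{n,0}(X)\geq2g$, while $\Ivol(K_X)$ is a fixed multiple of $g-1$. So the order of growth in Theorem \ref{thm: main} is optimal for every $1\leq\kappa\leq n$.
\end{remark}

\section{Applications to the canonical bundle formula}\label{sec: application}

We use the notation of Section \ref{subsec: cbf}.

\begin{theorem}\label{thm: curve}
There is a constant $C=C(n,I)$ such that
\[
\deg\Sigma_f\leq C\cdot\big(\deg(K_Z+D_{\rm div}+D_{\rm mod})+3\big)
\]
for every klt-trivial fibration $f:(X,\De)\to Z$ onto a curve with $\dim X=n$ and $\De\in I$.
\end{theorem}

The points of $\Sigma_f$ contribute to the cohomology of $Z$ with coefficients in $\Vv_f$, but this cohomology need not be transcendental. We remedy this by a quadratic twist with moving branch points. The tool is the following property of the middle convolution.

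\begin{theorem}[{\cite[\S\S2.8--2.9]{Kat96}, see also \cite{DR07}}]\label{thm: Katz}
Let $\Ww$ be an irreducible complex local system on a dense open subset of $\mathbb A^1$, with non-trivial local monodromy at two or more points of $\mathbb A^1$. Let $\mathbb L_t$ be the rank one local system of $\sqrt{x-t}$, and let $j$ denote the open immersion into $\Pp^1$. Then the spaces $H^1(\Pp^1,j_*(\Ww\otimes\mathbb L_t))$ form an irreducible local system as $t$ varies in a dense open subset of $\mathbb A^1$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm: curve}]
Let $g$ be the genus of $Z$. Put $s=\deg\Sigma_f$ and $\ell=\deg L+3\geq2g+1$. We can assume that $s\geq2$. By Theorem \ref{thm: known} (3), $\iota\leq m_0$. By Lemma \ref{le: invariance}, the stalk of $\Vv_f$ at a very general point $z$ lies in $T(X'_z)_\Cc$. Applying Theorem \ref{thm: main} to $X'_z\to X_z$, we get $\rank\Vv_f\leq C$.

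\medskip

\noindent Step 1. We construct a family of covers of $X$ with small Hodge rank. Let $S_0\subset Z$ be the set of points whose fiber has a component which is non-reduced or lies in $\Supp\De$. At such a point the coefficient of $D_{\rm div}$ is at least $\min(I\cup\{1/2\})$. So $|S_0|\leq C\ell$. By \eqref{eq: psi}, $\iota L'$ is integral outside $S_0$. Fix a point $Q\notin\Sigma_f$. Every integral divisor on $Z$ is linearly equivalent to the sum of a multiple of $Q$ and an effective divisor of degree $g$. After multiplying $\psi$ by a function on $Z$, we can therefore assume that $L'$ is supported on a set $S$ with $|S|\leq C\ell$.

Put $a=|S|+g+2$. Let $\varphi\in H^0(Z,2aQ)$ be general. It defines a morphism $\varphi:Z\to\Pp^1$ of degree $2a$, which is injective on $\Sigma_f$ and maps $\Sigma_f$ into $\mathbb A^1$. For general $t\in\mathbb A^1$, let $X_t$ be a smooth projective model of the field
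\[
\Cc(X)\big(\psi^{1/\iota},\sqrt{\varphi-t}\big),
\]
which has degree $2\iota$ over $\Cc(X)$. We choose these models in a smooth family over a dense open set of $\mathbb A^1$.

Apply Theorem \ref{thm: polarization} to $(X,\De+\frac12\sum_{i=1}^6F_i)$, where the $F_i$ are general fibers. This pair has Iitaka volume $\ell$. We obtain $Y,\Lambda,N$ with $\vol(K_Y+\Lambda+N)\leq C\ell$ and $\ell F\preceq K_Y+\Lambda$, where $F$ is the class of a fiber. By \eqref{eq: psi}, the above extension is branched on $Y$ only along $\Lambda$ and along the fibers over $S\cup\varphi^{-1}(t)$. The sum $\Lambda'$ of these fibers satisfies $\Lambda'\preceq C\ell F\preceq C(K_Y+\Lambda)$. By \eqref{eq: covers},
\begin{equation}\label{eq: upper}
r(X_t)\leq C\ell.
\end{equation}

\medskip

\noindent Step 2. We find a holomorphic top form on $X_t$. The divisor $\lfloor L'\rfloor+\varphi^*(t)-aQ$ has degree at least $-2-|S|+a=g$, so it has a non-zero section $h\in\Cc(Z)$. Consider the rational $n$-form
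\[
\omega_t=h\,\sqrt{\varphi-t}\ \psi^{1/\iota}\omega_0
\]
on $X_t$. By \eqref{eq: psi}, its divisor as a multivalued form on $X$ is at least $-\De-\frac12f^*\varphi^*(t)$. The pair $(X,\De+\frac12f^*\varphi^*(t))$ is klt. Hence $\omega_t$ is square integrable, and so it is holomorphic on $X_t$.

Shrink $Z^\circ$ so that it is affine and $\varphi$ is finite and \'etale from $Z^\circ$ onto its image. Let $X_t^\circ$ be the base change of $X'$ to the double cover of $Z_t^\circ=Z^\circ\setminus\varphi^{-1}(t)$ defined by $\sqrt{\varphi-t}$. We can assume that it is an open subset of $X_t$. The Leray spectral sequence gives inclusions
\[
\mathbb H_t:=H^1\big(Z,j_*(\Vv_f\otimes\varphi^*\mathbb L_t)\big)\subset H^1(Z_t^\circ,\Vv_f\otimes\varphi^*\mathbb L_t)\subset H^n(X_t^\circ,\Cc),
\]
which are inclusions of local systems in $t$. The form $\omega_t$ is a square integrable holomorphic $1$-form on $Z_t^\circ$ with values in $\Vv_f\otimes\varphi^*\mathbb L_t$. By \cite{Zuc79}, its class lies in $\mathbb H_t$. This class is not zero, because $H^{n,0}(X_t)$ injects into the cohomology of every dense Zariski open subset.

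For very general $t$, Lemma \ref{le: invariance} now shows that the image of $T(X_t)_\Cc$ in $H^n(X_t^\circ,\Cc)$ meets $\mathbb H_t$ in a non-zero subspace invariant under monodromy in $t$. So $r(X_t)$ is at least the rank of some irreducible constituent of $\mathbb H$.

\medskip

\noindent Step 3. The local system $\varphi_*\Vv_f$ is semisimple. Let $\Ww$ be an irreducible summand. As $\Vv_f$ is irreducible, it is a quotient of $\varphi^*\Ww$. Thus $\Ww$ has non-trivial local monodromy at the $s$ points of $\varphi(\Sigma_f)$. By Theorem \ref{thm: Katz}, the irreducible constituents of $\mathbb H$ are the systems $H^1(\Pp^1,j_*(\Ww\otimes\mathbb L_t))$. The local monodromy of $\Ww\otimes\mathbb L_t$ at $t$ is $-1$. So the Euler characteristic formula gives
\[
\dim H^1(\Pp^1,j_*(\Ww\otimes\mathbb L_t))\geq s+\rank\Ww-2\rank\Ww\geq s-2a\rank\Vv_f.
\]
Combining this with Step 2 and \eqref{eq: upper}, we obtain $s\leq C\ell$.
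\end{proof}

\begin{corollary}\label{cor: higher base}
There is a constant $C=C(n,I)$ with the following property. Let $(X,\De)$ be a projective klt pair of dimension $n$ with $\De\in I$ and $K_X+\De$ semi-ample. Let $f:X\to Z$ be its Iitaka fibration, and assume that $0<k=\dim Z<n$. Then there are a normal projective variety $Z_1$ birational to $Z$ and a base-point free divisor $H$ on $Z_1$, defining a birational morphism, such that
\[
H^k+\Sigma_f\cdot H^{k-1}\leq C\cdot\Ivol(K_X+\De).
\]
Here $\Sigma_f$ is the monodromy divisor on $Z_1$.
\end{corollary}

\begin{proof}
As at the beginning of Section \ref{sec: polarization}, take a log resolution $(Y,\De_Y)$ on which the moving part $H$ of $|\lfloor m_0(K_X+\De)\rfloor|$ is free. Add $4n+2$ general members of $|H|$ to $\De_Y$ with coefficient $1/2$. The new pair is klt, its log canonical class is $K_Y+\De_Y+(2n+1)H$, and its Iitaka volume is at most $C\Ivol(K_X+\De)$. By Theorem \ref{thm: known} (1), a minimal model program with scaling ends with a good minimal model $(X_1,\De_1)$. Let $f_1:X_1\to Z_1$ be its Iitaka fibration, with $K_{X_1}+\De_1\sim_\Qq f_1^*L_1$.

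Extremal rays have length at most $2n$. So every step of the program is $H$-trivial, and $K_{X_1}+\De_1-H$ is nef. Therefore $H$ descends to a free divisor on $Z_1$ defining a birational morphism, and $L_1-H$ is nef. In particular
\[
1\leq H^k\leq L_1^k\leq C\Ivol(K_X+\De).
\]
The generic fibers of $f$ and $f_1$ are crepant birational, so they have the same monodromy divisor on $Z_1$.

Let $\Gamma\subset Z_1$ be the intersection of $k-1$ general members of $|H|$. By Bertini's theorem, $f_1$ restricts to a klt-trivial fibration $f_\Gamma$ over the smooth curve $\Gamma$. Its coefficients lie in a fixed DCC set. By adjunction, its log canonical divisor is pulled back from a divisor of degree
\[
(L_1+(k-1)H)\cdot H^{k-1}\leq kL_1^k.
\]
By the Zariski--Lefschetz theorem, $\Vv_{f_1}$ stays irreducible on $\Gamma$, so it restricts to $\Vv_{f_\Gamma}$. The curve $\Gamma$ meets $\Sigma_f$ transversally in general points. Hence $\Sigma_f\cdot H^{k-1}\leq\deg\Sigma_{f_\Gamma}$, and Theorem \ref{thm: curve} completes the proof.
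\end{proof}

Suppose in addition that $\Ivol(K_X+\De)$ is bounded above. Take the image of $Z_1$ under $|H|$, and remove its singular locus and the image of $\Sigma_f$ in codimension one. The projective local system of $\Vv_f$ extends over what remains. By Corollary \ref{cor: higher base}, these smooth open varieties belong to a bounded family.

\begin{remark}
For elliptic surfaces one has the stronger inequality $\deg\Sigma_f\leq12\deg D_{\rm mod}$. Our argument does not remove the terms $K_Z$ and $D_{\rm div}$ from Theorem \ref{thm: curve}, and we do not know whether this can be done in general.
\end{remark}

\end{document}
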